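# The three-dimensional Zakharov system: no radial grow-up at any energy, and non-radial blow-up or grow-up below the ground state

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every radial solution of the 3D Zakharov system is bounded in the energy space in terms of its mass, its energy and the time distance to the ends of its lifespan. Hence radial solutions never become unbounded in infinite time, at any energy, and the blow-up time depends continuously on radial data. In particular, the Guo–Nakanishi–Wang dichotomy below the ground state is a dichotomy between scattering and finite-time blow-up, and we bound the lifespan explicitly. We also prove the blow-up-or-grow-up half of their theorem with no symmetry or decay assumption.

## 1. Introduction

We study the Zakharov system on $\mathbb R^3$ in the form
$$
iu_t+\Delta u+nu=0,\qquad n_t+\operatorname{div}v=0,\qquad v_t+\nabla(n-|u|^2)=0. \tag{Z}
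$$
The energy space $\mathcal E$ consists of the triples $U=(u,n,v)\in H^1\times L^2\times L^2$ with $n,v$ real and $\operatorname{curl}v=0$. We call $U$ radial if $u,n$ are radial and $v=v_r(|x|)x/|x|$. The mass and energy
$$
m=\int|u|^2,\qquad H=\int|\nabla u|^2-n|u|^2+\tfrac12(n^2+|v|^2)
$$
are conserved. We write $(T_-,T_+)$ for the maximal interval of existence, and put
$$
G(t)=\|\nabla u(t)\|_2^2,\qquad A(t)=\big(\|n(t)\|_2^2+\|v(t)\|_2^2\big)^{1/2}.
$$
*Grow-up* means that $T_+=\infty$ and $\sup_{t\ge0}\|U(t)\|_{\mathcal E}=\infty$, or the same in negative time.

This is the system of Guo, Nakanishi and Wang [GNW]. Indeed, the scaling $(u,N)\mapsto(\lambda u,\lambda^2N)(\lambda^2t,\lambda x)$ with $\lambda=1/\alpha$ makes their sound speed $\alpha$ equal to $1$. One then conjugates $u$ and sets $n=\operatorname{Re}N$, $v=-\nabla|\nabla|^{-1}\operatorname{Im}N$. In their notation, $m=2M$ and $H=2E_Z$.

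Let $Q$ be the positive radial solution of $-\Delta Q+Q=Q^3$, and set
$$
q=\|Q\|_2^2,\qquad K(u)=\|\nabla u\|_2^2-\tfrac34\|u\|_4^4 .
$$
Since $\|\nabla Q\|_2^2=3q$ and $\|Q\|_4^4=4q$, the condition $E_ZM<E_S(Q)M(Q)$ of [GNW] reads $mH<q^2$.

### Previous results

* Merle [M] proved that radial solutions with $H<0$ blow up in finite time or grow up.
* The main theorem of [GNW] treats radial data with $mH<q^2$. (a) If $K(u_0)\ge0$, the solution scatters. (b) If $K(u_0)<0$, it blows up in finite time or grows up, in each time direction.
* Guo and Nakanishi [GN2] extended the radial classification slightly above the ground state. Their unbounded class also allows both blow-up and grow-up.
* Yin [Yi] constructed particular radial solutions that blow up in finite time.
* Liu [L] proved that all radial solutions with $H<0$ blow up in finite time, in dimensions two and three.

To my knowledge, grow-up had not been excluded at positive energy, and no general unboundedness criterion was known without symmetry, even for $H<0$. Holmer and Roudenko [HR] noted that finite variance is not known to help for this system. For the cubic NLS, they proved non-radial blow-up or grow-up below the ground state, and Yang [Ya] recently proved finite-time blow-up.

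### New results

**Theorem 1 (no radial grow-up).** For every $\beta\ge1$ there is $C_\beta$ such that every radial solution in $\mathcal E$ with $m\le\beta$ and $H\le\beta$ satisfies
$$
\|U(t)\|_{\mathcal E}\le\exp\Big(C_\beta\big[1+(T_+-t)^{-3}+(t-T_-)^{-3}\big]\Big),\qquad T_-<t<T_+,
$$
where $\infty^{-3}=0$. In particular, either $T_+<\infty$ or $\sup_{t\ge0}\|U(t)\|_{\mathcal E}<\infty$.

**Theorem 2 (below the ground state).** Let $U(0)\in\mathcal E$ satisfy $mH<q^2$ and $K(u(0))<0$.

1. If $U(0)$ is radial, the solution blows up in finite time in both directions. With $\delta=1-m\max(H,0)/q^2$ and an absolute constant $C$,
$$
T_+-T_-\le C\big(\delta^{-1/2}m+\delta^{-3/2}m^2\big).
$$
2. With no symmetry or decay assumption,
$$
\limsup_{t\uparrow T_+}\|U(t)\|_{\mathcal E}=\limsup_{t\downarrow T_-}\|U(t)\|_{\mathcal E}=\infty .
$$

For sound speed $\alpha$, the term $\delta^{-1/2}m$ becomes $\delta^{-1/2}m/\alpha$.

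At general energy, the virial argument gives only a time-averaged bound on $G$. We pass to a pointwise bound using the following estimate, which needs no symmetry.

**Theorem 3 (growth estimate).** Every solution in $\mathcal E$ with $m,H\le\beta$ satisfies, for all $s,t\in(T_-,T_+)$,
$$
A(t)\le2\max(1,A(s))\exp\Big(C_\beta\Big|\int_s^t\|u(t')\|_{H^1}^2\,dt'\Big|\Big).
$$
In particular, $T_+<\infty$ implies $\int_0^{T_+}G\,dt=\infty$.

**Corollary 4.**

1. On the radial subspace of $\mathcal E$, the map $U(0)\mapsto T_+\in(0,\infty]$ is continuous. Thus every radial finite-time blow-up persists under small radial perturbations.
2. In the nine-set and threshold classifications of [GN2], every unbounded alternative is finite-time blow-up. For example, there are solutions that scatter as $t\to-\infty$ and blow up at a finite positive time.

Only Corollary 4(2) depends on [GN2]. I do not prove finite-time blow-up for non-radial data, and I do not change the scattering statement (a) of [GNW].

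## 2. Preliminaries

We use the standard local theory [BC, GTV, OT]:

* Data in $\mathcal E$ have a unique maximal solution in $C((T_-,T_+);\mathcal E)$. The existence time is bounded below in terms of the norm, so $\|U(t)\|_{\mathcal E}\to\infty$ at a finite endpoint.
* Mass, energy and radial symmetry are preserved.
* If data converge in $\mathcal E$, the solutions eventually exist, and converge uniformly, on each compact subinterval of the limit's lifespan.
* Data in $\bigcap_sH^s$ give solutions with that regularity throughout their lifespan. We call these solutions smooth.

The system is invariant under the time reversal $U(t)\mapsto(\bar u,n,-v)(-t)$.

### Local conservation laws

Define
$$
\rho=|u|^2,\quad j=\operatorname{Im}(\bar u\nabla u),\quad p=j+nv,\quad \Gamma=\operatorname{Re}(\nabla\bar u\otimes\nabla u),\quad W=v\otimes v .
$$
The energy density satisfies
$$
e=|\nabla u|^2+\tfrac12|v|^2+\tfrac12(n-\rho)^2-\tfrac12\rho^2\ \ge\ |\nabla u|^2-\tfrac12\rho^2. \tag{2.1}
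$$
The stress tensor is
$$
S=2\Gamma+W+\big(\tfrac12n^2-\tfrac12|v|^2-n\rho\big)I
=2\Gamma+W+(e-\operatorname{tr}\Gamma-\operatorname{tr}W)I. \tag{2.2}
$$
For smooth solutions, using $\operatorname{curl}v=0$,
$$
j_t=-2\operatorname{div}\Gamma+\tfrac12\nabla\Delta\rho+\rho\nabla n,\qquad
(nv)_t=-\operatorname{div}W+\tfrac12\nabla(|v|^2-n^2)+n\nabla\rho .
$$
Thus the local mass and momentum laws are
$$
\rho_t+2\operatorname{div}j=0,\qquad p_t+\operatorname{div}S=\tfrac12\nabla\Delta\rho. \tag{2.3}
$$
All these densities depend continuously in $L^1$ on $U\in\mathcal E$. So (2.3) holds in distributions for every solution in $\mathcal E$.

### Variational facts

The sharp Gagliardo–Nirenberg inequality [W], with equality at $Q$, is
$$
\|f\|_4^4\le\frac4{3\sqrt3\,q}\|f\|_2\|\nabla f\|_2^3. \tag{2.4}
$$
Apply it to $f(\lambda_1x_1,\lambda_2x_2,\lambda_3x_3)$ and minimize over $\lambda_1\lambda_2\lambda_3=1$. This gives $\|f\|_4^4\le\frac4q\|f\|_2\prod_i\|\partial_if\|_2$. Hence, for each unit vector $\omega$,
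$$
\tfrac12\|f\|_4^4\le q^{-1}\|f\|_2\,\|\partial_\omega f\|_2\,\big(\|\nabla f\|_2^2-\|\partial_\omega f\|_2^2\big). \tag{2.5}
$$

Also $G+\frac12A^2=H+\int n\rho\le H+Cm^{1/4}G^{3/4}A$. For $m,H\le\beta$, Young's inequality gives
$$
\|u\|_{H^1}^2\le C_\beta(1+A^4),\qquad A^2\le C_\beta(1+G^{3/2}). \tag{2.6}
$$

**Lemma 5.** Under the hypotheses of Theorem 2, put $h=q^2/m$. Then $H<h$, and $G(t)>3h$ throughout the lifespan.

*Proof.* Note that $m>0$ because $K(u(0))<0$. By (2.4), $K(u(0))<0$ implies $G(0)<G(0)^{3/2}/\sqrt{3h}$, so $G(0)>3h$. If $G=3h$ at some time, then (2.1) and (2.4) give $H\ge3h-2h=h$, contrary to $mH<q^2$. ∎

## 3. Proof of the growth estimate

We use a normal form for the high–low interaction, as in [GN1]. Summing increments of the wave norm over short intervals is in the spirit of [CHT]. The point here is to bound each increment by the time integral of $\|u\|_{H^1}^2$, with no loss in the power of $A$.

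For an interval $J$ write $Z_J=\|u\|_{L^2(J;H^1)}$.

**Lemma 6.** There is an absolute constant $c_0\in(0,1]$ with the following property. Let $U$ be a smooth solution on a compact interval $J$. Suppose that $\Lambda\ge1$, $\sup_JA\le\Lambda$ and $0<|J|\le c_0\Lambda^{-4}$. Then
$$
|A(t)-A(s)|\lesssim|J|^{-1/4}Z_J^2\qquad(s,t\in J).
$$

*Proof.* Let $k,l\ge1$ be dyadic. Let $P_{\le k}$ be the usual smooth Fourier cutoff, with symbol $1$ on $|\xi|\le k$ and support in $|\xi|\le2k$. Put $P_1=P_{\le1}$ and $P_k=P_{\le k}-P_{\le k/2}$ for $k\ge2$. Define
$$
\|f\|_*^2=\sum_kk^2\|P_kf\|_3^2,\qquad Y^2=\int_J\|u\|_*^2\,dt<\infty .
$$
The Littlewood–Paley inequality gives $\|f\|_{W^{1,3}}\lesssim\|f\|_*$. We claim that
$$
Y\lesssim|J|^{-1/4}Z_J. \tag{3.1}
$$

*Low frequencies.* By Bernstein's inequality, the frequencies $k<8\Lambda^2$ contribute $O(\Lambda Z_J)$ to $Y$.

*Normal form.* For $k\ge8\Lambda^2$, let $\tilde P_k$ have smooth symbol equal to $1$ on $k/4\le|\xi|\le4k$ and supported in $k/8\le|\xi|\le8k$. Set
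$$
b_k=P_{\le k/8}u,\qquad \psi_k=(-\Delta)^{-1}\tilde P_kn,\qquad w_k=P_k(u-\psi_kb_k).
$$
Since $P_k(nb_k)=-P_k(b_k\Delta\psi_k)$, we have $(i\partial_t+\Delta)w_k=F_k$, where
$$
F_k=P_k\big[-n(u-b_k)-2\nabla\psi_k\cdot\nabla b_k-i(\partial_t\psi_k)b_k+\psi_kP_{\le k/8}(nu)\big].
$$
Put $c_k(t)=\|\tilde P_kn\|_2+\|\tilde P_kv\|_2$. Using $n_t=-\operatorname{div}v$,
$$
k^2\|\psi_k\|_2+k\|\nabla\psi_k\|_2+k\|\partial_t\psi_k\|_2\lesssim c_k,\qquad\sum_kc_k^2\lesssim\Lambda^2 .
$$
By Bernstein's and Hölder's inequalities, $\|P_{\le k/8}(nu)\|_3\lesssim k\|nu\|_{3/2}\lesssim k\Lambda\|u\|_{H^1}$. Estimating each product in $F_k$ in $L^2\cdot L^3\subset L^{6/5}$, we find
$$
k\|F_k\|_{6/5}\lesssim\Lambda\sum_{l\ge k/4}\frac kl\,l\|P_lu\|_3+c_k\|u\|_{W^{1,3}}+c_k\Lambda\|u\|_{H^1}.
$$
Therefore, at each time,
$$
\big\|k\|F_k\|_{6/5}\big\|_{\ell^2_k}\lesssim\Lambda\|u\|_*+\Lambda^2\|u\|_{H^1}. \tag{3.2}
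$$
The correction term satisfies
$$
k\|\psi_kb_k\|_3\lesssim k\|\psi_k\|_6\|u\|_6\lesssim c_k\|u\|_{H^1},\qquad
k\|\psi_kb_k\|_2\lesssim k\|\psi_k\|_3\|u\|_6\lesssim k^{-1/2}c_k\|u\|_{H^1}.
$$
Summing over $k\ge8\Lambda^2$,
$$
\big\|k\|P_ku-w_k\|_3\big\|_{\ell^2_k}\lesssim\Lambda\|u\|_{H^1},\qquad
\big\|k\|w_k\|_2\big\|_{\ell^2_k}\lesssim\|u\|_{H^1}. \tag{3.3}
$$

*Strichartz estimate.* For every $t_0\in J$, the endpoint theorem of [KT] gives
$$
\|w_k\|_{L^4(J;L^3)}\lesssim\|w_k(t_0)\|_2+\|F_k\|_{L^2(J;L^{6/5})}.
$$
Average over $t_0$ and use Hölder's inequality in time:
$$
\|w_k\|_{L^2(J;L^3)}\lesssim|J|^{-1/4}\|w_k\|_{L^2(J;L^2)}+|J|^{1/4}\|F_k\|_{L^2(J;L^{6/5})}.
$$
Multiply by $k$, take the $\ell^2$ norm, and use (3.2), (3.3) and the low-frequency bound. We obtain
$$
Y\lesssim\big(\Lambda+|J|^{-1/4}+|J|^{1/4}\Lambda^2\big)Z_J+|J|^{1/4}\Lambda\,Y .
$$
Since $|J|^{1/4}\Lambda\le c_0^{1/4}$, this proves (3.1) for small $c_0$.

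*Conclusion.* The pair $(n,v)$ solves a skew-adjoint system with forcing $(0,\nabla\rho)$. Thus
$$
|A(t)-A(s)|\le\int_J\|\nabla\rho\|_2\le2\int_J\|\nabla u\|_3\|u\|_6\lesssim YZ_J\lesssim|J|^{-1/4}Z_J^2.\qquad∎
$$

**Proof of Theorem 3.** By approximation, we may assume that $U$ is smooth. Suppose that $\Lambda\ge1$, that $\sup_JA\le\Lambda$, and that the values of $A$ at the ends of $J$ differ by at least $\Lambda/2$. We claim that
$$
Z_J^2\ge c_\beta>0. \tag{3.4}
$$

If $|J|>c_0\Lambda^{-4}$, split $J$ into intervals with lengths between $\frac12c_0\Lambda^{-4}$ and $c_0\Lambda^{-4}$. Summing Lemma 6 over them gives $\Lambda\lesssim\Lambda Z_J^2$.

If $|J|\le c_0\Lambda^{-4}$, Lemma 6 gives $\Lambda|J|^{1/4}\lesssim Z_J^2$, while (2.6) gives $Z_J^2\le C_\beta\Lambda^4|J|$. Hence $0<Z_J^2\le C_\beta Z_J^8$. This proves (3.4) in both cases.

Now put $\Lambda_0=\max(1,A(s))$ and $t_0=s$. Moving from $s$ towards $t$, let $t_i$, for $i\ge1$, be the first time at which $A=2^i\Lambda_0$, if there is one. Then (3.4) applies between $t_{i-1}$ and $t_i$ with $\Lambda=2^i\Lambda_0$. So the number $\nu$ of these times is at most $c_\beta^{-1}\big|\int_s^t\|u\|_{H^1}^2\big|$, and $A(t)\le2^{\nu+1}\Lambda_0$.

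The blow-up criterion follows from (2.6) and the local theory. ∎

## 4. Radial solutions

We use Merle's localized momentum identity [M] and two devices that appear in Liu's paper [L]. The first is a multiplier that retains a weighted $n^2$ term near the origin. The second is a localization radius that moves at subsonic speed. Here the radius vanishes at both ends of a time interval, which gives an estimate with no boundary terms and no sign condition on $H$.

**Lemma 7.** Let $U$ be a radial solution on a compact interval $J$ of length $L>0$. Put
$$
d(t)=\operatorname{dist}(t,\partial J),\qquad g=\frac{\int_Jd^5G\,dt}{\int_Jd^5\,dt}.
$$
For $0<\varepsilon\le1/6$, with an absolute constant $C$,
$$
g\le3H+6\varepsilon\sqrt{mg}+\frac C{(\varepsilon L)^2}\big(m+m^{3/2}\sqrt g\big). \tag{4.1}
$$

*Proof.* We may assume that $U$ is smooth. In the interior of $J$ set
$$
R=\varepsilon d(t),\qquad\theta=\frac{|x|^2}{R^2+|x|^2},\qquad a=(1-\theta)x,\qquad V(t)=\int a\cdot p\,dx .
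$$
Direct calculation gives
$$
\nabla a=(1-\theta)I-2\theta(1-\theta)\frac{x\otimes x}{|x|^2}\le(1-\theta)I,\qquad
\sigma:=3-\operatorname{div}a=5\theta-2\theta^2\in[3\theta,5\theta],
$$
and
$$
|a|\le R\sqrt\theta,\qquad|\partial_Ra|\le\sqrt\theta,\qquad|\Delta\operatorname{div}a|\le CR^{-2}.
$$
By (2.3), except at the midpoint of $J$,
$$
V'=\int\partial_ta\cdot p+\int\nabla a:S-\tfrac12\int\rho\,\Delta\operatorname{div}a .
$$

By (2.2), $\operatorname{tr}S=3e-|\nabla u|^2-2|v|^2$. Since $\Gamma,W\ge0$,
$$
\nabla a:S\le3e-|\nabla u|^2-\big(2+\theta-\tfrac\sigma2\big)|v|^2-\sigma\big(\tfrac12n^2-n\rho\big).
$$
Here $2+\theta-\frac\sigma2=2-\frac32\theta+\theta^2\ge1$, and $\frac12n^2-n\rho\ge\frac14n^2-\rho^2$. Setting $D=\int(|v|^2+\frac14\theta n^2)$, we obtain
$$
\int\nabla a:S\le3H-G-D+5\int\theta\rho^2 .
$$
The radial Sobolev inequality $|x|^2|u|^2\lesssim\sqrt{mG}$ and the bound $\theta\le|x|^2/R^2$ give
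$$
\int\theta\rho^2\lesssim R^{-2}m^{3/2}\sqrt G .
$$

Next, $\int\sqrt\theta\,|p|\le\sqrt{mG}+D$. Since $|R'|=R/d=\varepsilon$,
$$
\Big|\int\partial_ta\cdot p\Big|+\frac5d|V|\le6\varepsilon\big(\sqrt{mG}+D\big).
$$
As $6\varepsilon\le1$, the term $D$ is absorbed, and
$$
(d^5V)'\le d^5\Big[3H-G+6\varepsilon\sqrt{mG}+C(\varepsilon d)^{-2}\big(m+m^{3/2}\sqrt G\big)\Big].
$$
The function $d^5V$ tends to zero at both ends of $J$. Integrate and divide by $\int_Jd^5$. For the probability measure proportional to $d^5dt$, the means of $d^{-2}$ and $d^{-4}$ are $O(L^{-2})$ and $O(L^{-4})$. The Cauchy–Schwarz inequality now gives (4.1). ∎

**Proof of Theorem 1.** Fix $t$ and let $\tau=\min\{1,\frac12(T_+-t),\frac12(t-T_-)\}$. Apply Lemma 7 on $[t-\tau,t+\tau]$ with $\varepsilon=1/6$. Young's inequality gives $g\le C_\beta\tau^{-4}$, and therefore
$$
\int_{t-\tau/2}^{t+\tau/2}\|u\|_{H^1}^2\,dt'\le C_\beta\tau^{-3}.
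$$
Choose $s$ in this last interval with $G(s)\le C_\beta\tau^{-4}$. By (2.6), $A(s)\le C_\beta\tau^{-3}$. Theorem 3 gives $A(t)\le\exp(C_\beta\tau^{-3})$. By (2.6), a bound of the same form holds for $\|u(t)\|_{H^1}$. ∎

**Proof of Theorem 2(1).** Take any compact interval of length $L$ in the lifespan. By Lemma 5, $g\ge3h=3q^2/m$. Also $3H\le3(1-\delta)h\le(1-\delta)g$. Dividing (4.1) by $g$ gives
$$
\delta\le C_1\Big(\varepsilon m+\frac{m^2}{\varepsilon^2L^2}\Big).
$$
Choose $\varepsilon=\min\{1/6,\ \delta/(2C_1m)\}$. Then
$$
L\le(2C_1/\delta)^{1/2}\,m/\varepsilon\lesssim\delta^{-1/2}m+\delta^{-3/2}m^2.\qquad∎
$$

**Proof of Corollary 4.** The local theory shows that $T_+$ is lower semicontinuous. Suppose that upper semicontinuity fails. Then there are radial data $U_k(0)\to U(0)$ and $\tau>0$ such that $T:=T_+(U)<\infty$ and $T_+(U_k)\ge T+\tau$. Theorem 1 bounds $U_k$ on $[T/2,T)$, uniformly in $k$. By continuous dependence, $U$ is bounded there, which contradicts $T<\infty$. This proves (1).

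The unbounded classes of [GN2] consist of radial solutions whose energy norm has infinite upper limit at $T_+$ or $T_-$. By Theorem 1, that endpoint is finite. The example follows because [GN2] shows that all nine classes are nonempty. ∎

## 5. Non-radial solutions: proof of Theorem 2(2)

The difficulty is that a concentration of mass may move, and we have no relation between its velocity and its momentum. We avoid this by using only the stress orthogonal to the direction of motion.

Step 2 below is a div–curl argument, related to interaction Morawetz identities and to the rank constraints on singular measures in [DR]. We prove it directly.

By time reversal and the local theory, it suffices to derive a contradiction from
$$
T_+=\infty,\qquad\sup_{t\ge0}\|U(t)\|_{\mathcal E}<\infty. \tag{5.1}
$$
In this section, constants $C$ depend only on this supremum. Recall from Lemma 5 that $H<h=q^2/m$ and $G(t)>3h$.

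### Step 1. The large-scale limit

For $F\in\{\rho,j,p,\Gamma,W,e,S\}$ put
$$
F^L(t,x)=L^3F(Lt,Lx),\qquad0\le t\le1 .
$$
By (5.1), these functions are bounded in $L^\infty_tL^1_x$. Along a sequence $L\to\infty$, they converge weak-$*$ in the dual of $L^1((0,1);C_0(\mathbb R^3))$. From now on, $L$ runs along this sequence.

Each limit is a weak-$*$ measurable family $\bar F_t$ of measures with uniformly bounded total variation. Write $\mu_t=\bar\rho_t$. For almost every $t$,
$$
\bar\Gamma_t\ge0,\qquad\bar W_t\ge0,\qquad
\bar S_t=2\bar\Gamma_t+\bar W_t+(\bar e_t-\operatorname{tr}\bar\Gamma_t-\operatorname{tr}\bar W_t)I. \tag{5.2}
$$
Under the rescaling, the term $\nabla\Delta\rho$ in (2.3) acquires a factor $L^{-2}$. Hence
$$
\partial_t\mu+2\operatorname{div}\bar j=0,\qquad\partial_t\bar p+\operatorname{div}\bar S=0. \tag{5.3}
$$

For bounded $C^1$ functions $\varphi$ with bounded gradient, (2.3) gives
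$$
\Big|\frac d{dt}\int\varphi\rho^L\,dx\Big|\le C\|\nabla\varphi\|_\infty .
$$
By the Arzelà–Ascoli theorem, we may therefore assume that $\mu_t$ is weak-$*$ continuous and that
$$
\int\varphi\rho^L(t)\,dx\to\int\varphi\,d\mu_t\quad\text{uniformly in }t,\text{ for each }\varphi\in C_0. \tag{5.4}
$$
Taking for $\varphi$ an exterior cutoff, and using $u(0)\in L^2$, we also get
$$
\limsup_{L\to\infty}\ \sup_{0\le t\le1}\int_{|x|\ge R}\rho^L(t)\,dx\le C/R. \tag{5.5}
$$

### Step 2. The stress at an atom of mass has rank at most one

We claim that for almost every $t$ and every $x$,
$$
\mu_t(\{x\})\,\bar S_t(\{x\})=2\,\bar p_t(\{x\})\otimes\bar j_t(\{x\}). \tag{5.6}
$$

Fix indices $k,l\in\{1,2,3\}$ and $\zeta\in C_c^\infty(\mathbb R^3)$ equal to $1$ near $0$. Put
$$
\kappa_\varepsilon(z)=z_l\,\zeta(z/\varepsilon),\qquad b_\varepsilon(t,x)=\int\kappa_\varepsilon(x-y)\,d\mu_t(y).
$$
Then $|b_\varepsilon|\le C\varepsilon$. By (5.3),
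$$
\nabla b_\varepsilon=\int\nabla\kappa_\varepsilon(x-y)\,d\mu_t(y),\qquad
\partial_tb_\varepsilon=-2\int\nabla\kappa_\varepsilon(x-y)\cdot d\bar j_t(y).
$$
The functions $\partial_i\kappa_\varepsilon$ are uniformly bounded and converge pointwise to $\delta_{il}\mathbf 1_{\{0\}}$ as $\varepsilon\to0$. So these derivatives of $b_\varepsilon$ are uniformly bounded, and for almost every $t$ and every $x$,
$$
\partial_ib_\varepsilon(t,x)\to\delta_{il}\,\mu_t(\{x\}),\qquad\partial_tb_\varepsilon(t,x)\to-2\bar j^{\,l}_t(\{x\}).
$$

Let $\phi\in C_c^\infty((0,1)\times\mathbb R^3)$. The function $\phi b_\varepsilon$ has compact support, and its first derivatives belong to $L^1_tC_0$. By mollification, it is an admissible test function in the $k$-th component of the momentum equation (5.3). The terms in which the derivative falls on $\phi$ are $O(\varepsilon)$. Dominated convergence gives
$$
\int_0^1\!\!\int\phi(t,x)\Big[\mu_t(\{x\})\,d\bar S^{kl}_t(x)-2\bar j^{\,l}_t(\{x\})\,d\bar p^{\,k}_t(x)\Big]dt=0 .
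$$
Take $\phi=\phi_1(t)\phi_2(x)$, with $\phi_2$ in a countable subset of $C_c^\infty$ that is dense in $C_0$. It follows that the measure in brackets vanishes for almost every $t$. Evaluating it on $\{x\}$ proves (5.6).

### Step 3. A lower bound for the energy of each atom

Fix $t_0\in(0,1)$ at which (5.2) and (5.6) hold, and which is a Lebesgue point of $t\mapsto\int\varphi\,d\bar e_t$ and $t\mapsto\int\varphi\,d\bar\Gamma_t$ for every $\varphi\in C_0$. Almost every time qualifies, because $C_0$ is separable and the total variations are uniformly bounded.

Let $x$ be an atom of $\mu_{t_0}$. Choose a unit vector $\omega=\omega(x)$ with $\bar j_{t_0}(\{x\})\in\mathbb R\omega$. By (5.6), $\bar S_{t_0}(\{x\})=P\otimes\omega$ for some vector $P$. Evaluating all measures at time $t_0$ on $\{x\}$, and using (5.2),
$$
0=\operatorname{tr}\bar S-\omega\cdot\bar S\omega=2\bar e-2\,\omega\cdot\bar\Gamma\omega-\operatorname{tr}\bar W-\omega\cdot\bar W\omega .
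$$
Since $\bar W\ge0$,
$$
\bar e_{t_0}(\{x\})\ge\omega\cdot\bar\Gamma_{t_0}(\{x\})\,\omega. \tag{5.7}
$$

### Step 4. The potential energy is small away from the large atoms

Let $\eta>0$. Let $x_1,\dots,x_\nu$ be the atoms of $\mu_{t_0}$ of mass at least $\eta$, where possibly $\nu=0$. Put $\omega_i=\omega(x_i)$.

For small $r>0$, choose smooth cutoffs $0\le\chi_i\le1$ with disjoint supports, such that $\chi_i=1$ on $B(x_i,r)$ and $\operatorname{supp}\chi_i\subset B(x_i,2r)$. Put $\Omega=\mathbb R^3\setminus\bigcup_iB(x_i,r)$.

We claim that there is $\tau>0$ such that, for $|t-t_0|<\tau$ and all large $L$, every cube of side $1/L$ meeting $\Omega$ has $\rho^L(t)$-mass less than $\eta$.

By (5.5), this holds for cubes outside a sufficiently large ball $B(0,R)$. Each point $y$ of the compact set $\Omega\cap\overline{B(0,R+1)}$ satisfies $\mu_{t_0}(\{y\})<\eta$. So there is a nonnegative $\varphi_y\in C_c$, equal to $1$ on some ball $B(y,2r_y)$, with $\int\varphi_y\,d\mu_{t_0}<\eta$. Cover the compact set by finitely many balls $B(y,r_y)$. The claim follows from (5.4) and the continuity of $\mu_t$.

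For such $t$ and $L$, put $f=u(Lt)$. Each unit lattice cube $\mathcal C$ meeting $L\Omega$ satisfies
$$
\int_{\mathcal C}|f|^4\le\|f\|_{L^2(\mathcal C)}\|f\|_{L^6(\mathcal C)}^3\lesssim\sqrt\eta\,\|f\|_{H^1(\mathcal C)}^3 .
$$
Summing over the cubes gives $\int_{L\Omega}|f|^4\le C\sqrt\eta$, with $C$ independent of $\eta$ and $r$. We now fix $\eta$ so small that
$$
\tfrac12\int_{L\Omega}|f|^4\le\gamma:=\tfrac12(h-H). \tag{5.8}
$$
The function $1-\sum_i\chi_i^2$ takes values in $[0,1]$ and vanishes outside $\Omega$. So (2.1), (5.8) and energy conservation imply
$$
\sum_i\int\chi_i^2\,e^L(t)\,dx\le H+\gamma=h-\gamma. \tag{5.9}
$$

### Step 5. The directional kinetic energy exceeds $h$

Set
$$
X=\sum_i\int\chi_i^2\,\omega_i\cdot\Gamma^L(t)\,\omega_i\,dx,\qquad f_i(x)=\chi_i(x/L)f(x),\qquad G=G(Lt).
$$
Then $0\le X\le G$ and $\|f_i\|_2^2\le m$. As $L\to\infty$ with $r$ fixed, uniformly in $t$,
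$$
\sum_i\|\partial_{\omega_i}f_i\|_2^2=X+o(1),\qquad\sum_i\|\nabla f_i\|_2^2\le G+o(1).
$$
Apply (2.5) to each $f_i$ with its own direction $\omega_i$, and note that $\sqrt m/q=h^{-1/2}$. Together with (5.8), this gives
$$
\tfrac12\|f\|_4^4\le y\,(G-X)+\gamma+o(1),\qquad y:=\sqrt{X/h}.
$$
Suppose that $X\le h$, so that $y\le1$. By (2.1) and $G>3h$,
$$
H\ge(1-y)G+hy^3-\gamma-o(1)\ge h(3-3y+y^3)-\gamma-o(1)\ge h-\gamma-o(1).
$$
The last step uses $2-3y+y^3=(1-y)^2(2+y)\ge0$. Since $H=h-2\gamma$, this is impossible for large $L$.

Thus $X>h$ for $|t-t_0|<\tau$ and all large $L$. In particular $\nu\ge1$. By (5.9),
$$
\sum_i\int\chi_i^2\big(e^L(t)-\omega_i\cdot\Gamma^L(t)\,\omega_i\big)\,dx\le-\gamma .
$$
Average over $|t-t_0|<\tau'$, where $\tau'<\tau$. Let $L\to\infty$, and then let $\tau'\to0$, using that $t_0$ is a Lebesgue point. Finally let $r\to0$. We obtain
$$
\sum_i\Big(\bar e_{t_0}(\{x_i\})-\omega_i\cdot\bar\Gamma_{t_0}(\{x_i\})\,\omega_i\Big)\le-\gamma<0 .
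$$
This contradicts (5.7). Hence (5.1) is impossible, and Theorem 2(2) is proved. ∎

## References

[BC] J. Bourgain, J. Colliander, *On wellposedness of the Zakharov system*, Int. Math. Res. Not. (1996), 515–546.

[CHT] J. Colliander, J. Holmer, N. Tzirakis, *Low regularity global well-posedness for the Zakharov and Klein–Gordon–Schrödinger systems*, Trans. Amer. Math. Soc. 360 (2008).

[DR] G. De Philippis, F. Rindler, *On the structure of $\mathcal A$-free measures and applications*, Ann. of Math. 184 (2016).

[GTV] J. Ginibre, Y. Tsutsumi, G. Velo, *On the Cauchy problem for the Zakharov system*, J. Funct. Anal. 151 (1997), 384–436.

[GN1] Z. Guo, K. Nakanishi, *Small energy scattering for the Zakharov system with radial symmetry*, Int. Math. Res. Not. (2014); arXiv:1203.3959.

[GN2] Z. Guo, K. Nakanishi, *Global dynamics above the ground state energy for the 3D Zakharov system*, arXiv:2608.14993.

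[GNW] Z. Guo, K. Nakanishi, S. Wang, *Global dynamics below the ground state energy for the Zakharov system in the 3D radial case*, Adv. Math. 238 (2013), 412–441.

[HR] J. Holmer, S. Roudenko, *Divergence of infinite-variance nonradial solutions to the 3d NLS equation*, Comm. Partial Differential Equations 35 (2010); arXiv:0906.0203.

[KT] M. Keel, T. Tao, *Endpoint Strichartz estimates*, Amer. J. Math. 120 (1998), 955–980.

[L] J. Liu, *Finite-time blow-up for radial negative-energy solutions of the Zakharov system in two and three dimensions*, arXiv:2611.38976.

[M] F. Merle, *Blow-up results of virial type for Zakharov equations*, Comm. Math. Phys. 175 (1996), 433–455.

[OT] T. Ozawa, Y. Tsutsumi, *Existence and smoothing effect of solutions for the Zakharov equations*, Publ. Res. Inst. Math. Sci. 28 (1992).

[W] M. Weinstein, *Nonlinear Schrödinger equations and sharp interpolation estimates*, Comm. Math. Phys. 87 (1983), 567–576.

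[Ya] B. Yang, *Finite-time blowup for the 3D focusing cubic nonlinear Schrödinger equation*, arXiv:2611.40675.

[Yi] Y. Yin, *Smooth asymptotically self-similar blow up for the scalar Zakharov system in dimension 3*, arXiv:2611.12052.
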